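# Bases of translates and critical exponents of generating sets in $L^p(\mathbb R)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $L^p(\mathbb R)$ has a Schauder basis of translates of one function for every $1<p<2$, the range in which this problem remained open. We also prove that the class of sets $\Lambda$ for which the $\Lambda$-translates of some function span $L^p(\mathbb R)$ grows strictly with $p\in[1,2]$, and we determine all possible ranges of exponents.

## 1. Introduction

Write $\tau_\lambda g(x)=g(x-\lambda)$ and $q=p/(p-1)$. A discrete set $\Lambda\subset\mathbb R$ is *$p$-generating* if $\{\tau_\lambda g\}_{\lambda\in\Lambda}$ is complete in $L^p=L^p(\mathbb R)$ for some $g$. Bruna, Olevskii and Ulanovskii [BOU] proved that $\Lambda$ is $1$-generating if and only if its Beurling–Malliavin density is infinite. Their introduction records two broader questions. Is there a Schauder basis of translates? Which sets admit a generator in a given space?

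### Bases

The basis problem goes back to Olson and Zalik [OZ] for $L^2$; for $L^p$ see [OSSZ, Problem 4.4]. The following was known.

* The translation set of a basis is uniformly discrete [OZ]. So there is no basis of translates in $L^1$ [BOU].
* There is no unconditional basis of translates for any $p$ [OZ, OSSZ, FOSZ].
* Freeman, Liehr and Taylor [FLT] recently constructed bases of translates for $2\le p<\infty$.
* For $1<p<2$ no basis was known. Even Schauder frames of uniformly discrete translates, where expansions need not be unique, were known only for $p>(1+\sqrt5)/2$ (Lev and Tselishchev [LT1]).

**Theorem A.** *Let $1<p\le2$. There are a real-valued $g\in L^p$ and real numbers $\lambda_1,\lambda_2,\dots$ such that $(\tau_{\lambda_n}g)$ is a Schauder basis of $L^p$, over either scalar field. Such functions $g$ are dense in real $L^p$.*

Together with [BOU, FLT], this completes the solution of the basis problem: **for $1\le p<\infty$, the space $L^p(\mathbb R)$ has a Schauder basis of translates if and only if $p>1$.** In particular, Schauder frames of uniformly discrete translates exist for all $p>1$. Unlike the frames in [LT1], our bases are not ordered by $|\lambda_n|$. The proof does not use [FLT].

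### Generating sets

A $p$-generating set is $r$-generating for every $r>p$ [OU1, §12.6]. Every unbounded set is $p$-generating for $p>2$ [FOSZ]. So the exponents of an infinite discrete set form a half-line with endpoint in $[1,2]$. Three half-lines were known to occur:

* $[1,\infty)$, for the sets in [BOU];
* $(2,\infty)$, for $\mathbb Z$ [AO];
* $(1,\infty)$, for $\{n+a_n\}$ with $0\ne a_n\to0$ [O, OU2, LT2].

To my knowledge, no set was known to distinguish two exponents in $(1,2]$. We show that all the remaining half-lines occur.

**Theorem B.** *Let $\mathcal P=[p_0,\infty)$ with $1<p_0\le2$, or $\mathcal P=(p_0,\infty)$ with $1<p_0<2$. There is a set $\Lambda=\{n+a_n\}_{n\in\mathbb Z}$, with $0\le a_n\le\frac13$ and $a_n\to0$, which is $p$-generating exactly for $p\in\mathcal P$.*

Theorem B does not characterize the $p$-generating sets. It shows that a characterization must be different for every $p\in[1,2]$.

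Theorem A is proved in §§2–4, and Theorem B in §§5–7, with independent notation. Both constructions use products with separated spectra, a device taken from [NO, LT1, LT2]. Both use the following standard fact.

**Lemma 1.** *Let $1<p<\infty$ and let $D\subset\mathbb R$ be closed and discrete. Functions whose Fourier transform lies in $C_c^\infty(\mathbb R\setminus D)$ are dense in $L^p$.*

*Proof.* Start with a function whose transform is in $C_c^\infty$. Multiply the transform by $1-\omega((t-t_0)/r)$, where $\omega$ is a smooth cut-off equal to $1$ near $0$. By Young's inequality the function changes by $O(r^{1/q})$ in $L^p$. Do this for the finitely many $t_0\in D$ in the support. ∎

## 2. Reduction of Theorem A to one step

In §§2–4 the scalars are real; a basis of real $L^p$ is also a basis of complex $L^p$. We fix $1<p\le2$. The constants $C$, and those implicit in $\asymp$, depend only on $p$.

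**Proposition 2.** *Let $g\in L^p$ have compact support and $\frac12\le\|g\|\le2$. Let $\|f\|=1$ and $\varepsilon,\rho>0$. There are a compactly supported $g'$ with $\|g'-g\|<\varepsilon$, finitely many reals $\lambda_j$, and vectors $v_j\in L^p$ with the following properties.*

1. *$(v_j)$ is a basis, with basis constant at most $C$, of a space $\mathbb Rf\oplus Z$. Here $Z$ is the range of a projection of norm at most $C$ in $L^p(\{\rho<|x|<\rho'\})$, for some finite $\rho'$.*
2. *$\|\sum c_j(\tau_{\lambda_j}g'-v_j)\|\le\varepsilon\|\sum c_jv_j\|$ for all scalars $c_j$.*

*Proof of Theorem A.* Let $g_0$ be any compactly supported unit vector. Put $\rho_0=1$, $\Omega_0=[-1,1]$, $Z_0=0$ and $W_0=L^p(\Omega_0)$, with its normalized Haar basis. Fix integers $0\le t(s)<s$, $s\ge1$, taking every nonnegative value infinitely often.

At step $s$, let $f_s$ be the first unused vector of the basis of $W_{t(s)}$. Apply Proposition 2 to $g_{s-1},f_s,\varepsilon_s,\rho_{s-1}$. This gives $g_s,\lambda_{s,j},v_{s,j},Z_s$ and $\rho'$. Put $\rho_s=\rho'+1$ and $\Omega_s=\{\rho_{s-1}<|x|\le\rho_s\}$. If $W'$ is the kernel of the projection onto $Z_s$, then
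$$L^p(\Omega_s)=Z_s\oplus W_s,\qquad W_s=W'\oplus L^p(\{\rho'<|x|\le\rho_s\}).$$
Since $L^p\cong\ell^p(L^p)\cong\ell^p(W')\oplus\ell^p(Z_s)$, Pełczyński's decomposition argument gives
$$W_s\cong W'\oplus\ell^p(W')\oplus\ell^p(Z_s)\cong L^p,$$
with constants depending only on $p$. Choose a normalized basis of $W_s$ with constant at most $C$, and continue.

The spaces $X_s=\mathbb Rf_s\oplus Z_s$ span a dense subspace of $L^p$. Consider the projection onto $X_1+\dots+X_s$ that annihilates the later spaces. It acts on each $L^p(\Omega_t)$ separately. For $t>s$ it is zero. For $t\le s$ it is the identity on $Z_t$ and a basis projection on $W_t$. These projections are therefore uniformly bounded. By property 1, the concatenated sequence $(v_{s,j})$ is a basis of $L^p$ with constant at most some $K=K(p)$.

Choose $\varepsilon_s\le2^{-s}/(8K)$, and so small that
$$\varepsilon_s\sum_j|c_j|\le2^{-s}\varepsilon_t\Big\|\sum_jc_jv_{t,j}\Big\|$$
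for all $t<s$ and all $c$. Then $g_s$ converges to some $g$, and property 2 holds for the $t$-th block with $g$ and $2\varepsilon_t$. Hence the operator $v_{s,j}\mapsto\tau_{\lambda_{s,j}}g$ is within $\sum 4K\varepsilon_s\le\frac12$ of the identity, so it maps a basis to a basis. We can make $g$ arbitrarily close to $g_0$, which gives the density statement. ∎

Here is the plan for Proposition 2. A small change of $g$ lets us write $f$ approximately as a long, highly redundant sum of distant translates. We put a norm on the coefficients for which truncations are bounded. A second small change of $g$, rapidly oscillating and far away, then forces the translates to have this norm.

## 3. Three tools

Fix $\theta\in(1/p,1)$, $d=\lceil40q^2\rceil$ and $\kappa=1/(2d)$. Fix an integer $a$ with $(1-\theta)a\ge d+1$. The unit mass at $x$ is $\delta_x$, and $\delta=\delta_0$.

### 3.1. Kernels

Let $0\le\Phi\le1$ be smooth and even, positive exactly on $(-1,1)$, and equal to $1$ on $[-\frac12,\frac12]$. For a power of two $L\ge2$, let $u_L$ be the uniform probability on $\{1,\dots,\lceil L^\theta\rceil\}$. Define on $\mathbb Z$
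$$\phi_L(k)=\Phi\Big(\frac k{L+1}\Big),\quad b_L=\delta-\phi_L,\quad\gamma_L=(\delta-u_L)^{*a},\quad h_L=\delta-\gamma_L.$$
The sequence $b_L$ is even and nonpositive, with support $J_L=\{\pm1,\dots,\pm L\}$. Also $\max|b_L|=1$, $L\le|\sum b_L|\le2L$, and $\gamma_L(0)=1$. We have
$$\|h_L\|_1\le C,\quad\|h_L\|_\infty\le CL^{-\theta},\quad\|h_L\|_p\le CL^{-1/(2q)},\quad\|\gamma_L*\phi_L\|_1\le CL^{-d}.\tag{1}$$
The first three bounds hold because $h_L$ is a fixed linear combination of $u_L,\dots,u_L^{*a}$. For the last, $\gamma_L*\phi_L$ is an average of $a$-th differences of $\phi_L$ with steps at most $\lceil L^\theta\rceil$. So it is bounded by $CL^{-(1-\theta)a}$ and is supported on at most $CL$ points. In particular $\|\gamma_L*b_L\|_1\le C$.

Call $\{ke_r:k\ne0,\ 1\le r\le R\}\subset\mathbb Z^R$ the *star*.

**Lemma 3.** *Let $\Gamma=\gamma_{L_1}\otimes\dots\otimes\gamma_{L_R}$, and suppose $\zeta=R\max_r\|h_{L_r}\|_p\le1$. Then $\|\Gamma-\delta\|_p\le2\zeta$.*

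*Let $F$ be finitely supported on the star, with values in a Banach space, and put $F_r(k)=F(ke_r)$. Let $F^\sharp$ be supported on the star, with $F^\sharp(ke_r)=(\gamma_{L_r}*F_r)(k)$ for $k\ne0$. Then*
$$\|\Gamma*F-F^\sharp\|_p\le C\zeta\|F\|_p,\qquad\|\Gamma*F\|_p\le C\|F\|_p.$$

*Proof.* Put $H=\max_r\|h_{L_r}\|_p$. Since $\gamma_L(0)=1$,
$$\|\Gamma-\delta\|_p^p\le(1+H^p)^R-1\le2RH^p,$$
and the same holds for any subproduct. In the convolution of $\Gamma$ with the part of $F$ on the $r$-th axis, replace all factors but the $r$-th by $\delta$. The total error is at most $CR^{1/p}H\sum_r\|F_r\|_p\le C\zeta\|F\|_p$.

The resulting function equals $F^\sharp$ except at the origin. Since $F_r(0)=0$, its norm there is at most $\sum_r\|h_{L_r}\|_q\|F_r\|_p\le\zeta\|F\|_p$. Finally, $\|F^\sharp\|_p\le C\|F\|_p$ by (1). ∎

### 3.2. A conditional basis

The next construction is a weighted dyadic analogue of Babenko's conditional bases.

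Let $\mathcal I=\{1,\dots,n\}$, with $n$ a power of two, and let $w_i\ne0$ be real. For a dyadic interval $I\subset\mathcal I$ put $w_I=\max_I|w_i|$, and let $i(I)$ be the first index attaining this maximum. Write $\hat I$ for the dyadic parent of $I$. Let $\mathcal L$ consist of the $n-1$ intervals $I\ne\mathcal I$ with $i(I)\ne i(\hat I)$. For $A\in\mathbb R^{\mathcal I}$ put
$$A_\circ=A_{i(\mathcal I)},\qquad\Delta_IA=A_{i(I)}-A_{i(\hat I)},\qquad\omega_I=\Big(\frac{|I|}n\Big)^\kappa\frac{w_I}{w_{\mathcal I}},$$
$$DA=(\omega_I\Delta_IA)_{I\in\mathcal L},\qquad\|A\|_*=|A_\circ|+\|DA\|_p.$$
Telescoping gives
$$A=A_\circ\mathbf 1_{\mathcal I}+\sum_{I\in\mathcal L}\Delta_IA\,\mathbf 1_I.\tag{2}$$
So $A\mapsto(A_\circ,DA)$ is a linear bijection onto $\mathbb R\times\mathbb R^{\mathcal L}$.

**Lemma 4.** *We have $\|A\mathbf 1_{[1,i]}\|_*\le C\|A\|_*$ for all $i$. The numbers $\beta_i=\|\mathbf 1_{\{i\}}\|_*/|w_i|$ satisfy*
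$$\beta_i|A_iw_i|\le C\|A\|_*,\qquad C^{-1}n^{-\kappa}\le w_{\mathcal I}\beta_i\le C.$$

*Proof.* Let $\{i\}=I_0\subset\dots\subset I_m=\mathcal I$ be the dyadic intervals containing $i$. Put $x_t=\omega_{I_t}|\Delta_{I_t}A|$ for $t<m$, and $x_m=|A_\circ|$. Since $\omega_{I_t}\le2^{-\kappa}\omega_{I_{t+1}}$,
$$y_t:=\omega_{I_t}|A_{i(I_t)}|\le\sum_{s\ge t}2^{-\kappa(s-t)}x_s.$$
Young's inequality gives $\|y\|_p\le C\|A\|_*$.

Let $A'=A\mathbf 1_{[1,i]}$ and $I\in\mathcal L$. If $i\notin\hat I$, then $\Delta_IA'$ is $0$ or $\Delta_IA$. For each $t\ge1$ there is one $I\in\mathcal L$ with $\hat I=I_t$, and for it $\omega_I|\Delta_IA'|\le\omega_I|\Delta_IA|+2y_t$. This proves the truncation bound. Subtracting consecutive truncations bounds $\beta_i|A_iw_i|$.

The bound on $y_0$, applied to $A=\mathbf 1_{\{i\}}$, gives the lower bound for $\beta_i$. For this $A$, at most one $I\in\mathcal L$ of each length has $\Delta_IA\ne0$, and then $w_I\le|w_i|$. Also $A_\circ\ne0$ only if $|w_i|=w_{\mathcal I}$. Summing a geometric series gives the upper bound. ∎

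### 3.3. Realizing a matrix by translates

Let $K$ be a finite set with a fixed-point-free involution. Write $c^+$ and $c^-$ for the even and odd parts of $c\in\mathbb R^K$.

**Lemma 5.** *Let $(\lambda_k)_{k\in K}$ be linearly independent over $\mathbb Q$. Let $\mathcal Y$ be a finite family of vectors in $\mathbb R^K$, each even or odd. Suppose $\mathcal Y$ is split into layers, where the vectors of layer $t$ have disjoint supports and entries bounded by $\alpha_t>0$. Put $\alpha=(\sum\alpha_t^p)^{1/p}$.*

*For any $\rho,\varepsilon'>0$ there are a compactly supported $\eta$ with $\|\eta\|\le2\alpha$, and unit vectors $u_y\in L^p$, $y\in\mathcal Y$, with disjoint bounded supports in $(\rho,\infty)$, such that for all $c$*
$$\Big\|\sum_kc_k\tau_{\lambda_k}\eta-\sum_{y}\langle c,y\rangle u_y\Big\|\le4\alpha\|c^-\|_p+\varepsilon'\|c\|_1.$$

*Proof.* Fix a layer $t$, with vectors $y_1,\dots,y_r$. Let $K_1,\dots,K_r$ be their supports and $K_0$ the rest of $K$. These sets are invariant under the involution. Put $z=\alpha_t^{-1}\sum y_j$, so that $|z_k|\le1$ and $z^2$ is even. Fix also an odd vector $\epsilon\in\{\pm1\}^K$, and choose $\vartheta_k$ with
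$$\cos2\pi\vartheta_k=z_k,\qquad\sin2\pi\vartheta_k=\epsilon_k\sqrt{1-z_k^2}.$$
Let $\psi\ne0$ be continuous and $1$-periodic, with the functions $\psi_j=\psi(\cdot-\frac j{r+1})$, $0\le j\le r$, disjointly supported.

By Kronecker's theorem there are $\xi,\xi'$ such that, modulo $1$ and to any desired accuracy,
$$\xi\lambda_k\approx\frac j{r+1}\quad(k\in K_j),\qquad\xi'\lambda_k\approx\vartheta_k\quad(k\in K).$$
These conditions are open, so we may take $\xi,\xi'$ rationally independent. For a long interval $B$ put
$$U_j=\nu\,\psi_j(\xi x)\cos(2\pi\xi'x)\mathbf 1_B(x),\qquad V_j=\nu\,\psi_j(\xi x)\sin(2\pi\xi'x)\mathbf 1_B(x),$$
where $\nu^{-p}=|B|\int_0^1|\psi|^p\int_0^1|\cos2\pi x|^p$. By equidistribution, the norms of all these functions tend to $1$ as $|B|\to\infty$. For $k\in K_j$, the translate $\tau_{\lambda_k}U_0$ is as close as we wish in $L^p$ to
$$z_kU_j+\epsilon_k\sqrt{1-z_k^2}\,V_j.$$

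Do this for every layer and each of the $Q$ odd sign vectors, using disjoint intervals $B\subset(\rho,\infty)$. Put $\eta=Q^{-1/p}\sum_{t,\epsilon}\alpha_tU_0^{t,\epsilon}$. For the vector $y_j$ of layer $t$, let $u_{y_j}$ be the normalization of $Q^{-1/p}\sum_\epsilon U_j^{t,\epsilon}$. Up to an error $\varepsilon'\|c\|_1$, the difference in the statement is
$$Q^{-1/p}\sum_{t,\epsilon,j}\alpha_t\Big(\sum_{k\in K_j}c_k^-\epsilon_k\sqrt{1-z_k^2}\Big)V_j^{t,\epsilon}.$$
Only $c^-$ appears, because $\epsilon\sqrt{1-z^2}$ is odd. The $V_j^{t,\epsilon}$ have disjoint supports and norms at most $2$.

The inner sum is a Rademacher sum over the pairs of the involution. Since $p\le2$, comparison with its second moment shows that the average over $\epsilon$ of its $p$-th absolute power is at most $2^p\sum_{K_j}|c_k^-|^p$. Summing over $j$ and $t$ finishes the proof. ∎

## 4. Proof of Proposition 2

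The Fourier transform of $g$ is entire and nonzero. By Lemma 1, convolutions of $g$ with Schwartz functions are dense, so the translates of $g$ span $L^p$. We may therefore assume
$$f=\sum_{\sigma=1}^s\mu_\sigma g_\sigma,\qquad g_\sigma=\tau_{t_\sigma}g,\qquad\mu_\sigma\ne0,$$
and enlarge $\rho$ so that $g$ and all $g_\sigma$ lie in $E=L^p[-\rho,\rho]$. To return to a nearby unit vector $\tilde f$, apply the map $xf+z\mapsto x\tilde f+z$ on $\mathbb Rf\oplus Z$, which is within $\|f-\tilde f\|$ of the identity. By splitting terms we make $s$ a power of two; the $t_\sigma$ need not be distinct.

Let $M\to\infty$ through powers of two. The symbols $O$ and $o$ refer to this limit. They may depend on $f$ and $g$, but not on the coefficient vectors. The constants $C$ still depend only on $p$.

**Step 1: many representations of $f$.** Let $N$ be the power of two with $M^{1/(4q)}\le N<2M^{1/(4q)}$, and put $S=N^d\ge M^{10q}$. Order
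$$\mathcal I=\{1,\dots,N\}^d\times\{1,\dots,s\}\times J_M^d$$
lexicographically. Its size $n$ is a power of two. For large $M$ we have $n\le M^{2d}$, so $n^\kappa\le M$. For $i=(j,\sigma,k)$ put $\sigma(i)=\sigma$ and
$$x_i=(k_1e_{j_1},\dots,k_de_{j_d})\in(\mathbb Z^N)^d,\qquad w_i=S^{-1}\mu_\sigma b_M(k_1)\cdots b_M(k_d).$$
We use §3.2 with these weights. Note that $w_{\mathcal I}=S^{-1}\max|\mu_\sigma|$.

Let $\Gamma_0=\gamma_M^{\otimes N}$ and $\Gamma=\Gamma_0^{\otimes d}$. By (1), Lemma 3 applies to $\Gamma_0$ with $\zeta=o(1)$. Define
$$TA=\Gamma*\sum_iA_iw_i\,\delta_{x_i}\,g_{\sigma(i)}\in\ell^p\big((\mathbb Z^N)^d;E\big).$$

A *round* is a set of indices with fixed $j$, and a *cell* is one with fixed $(j,\sigma)$. Both are dyadic intervals. A dyadic interval is *long* if it is a union of rounds, and *short* otherwise. Put
$$\ell(A)=A_\circ+\sum_{I\in\mathcal L\text{ long}}\frac{|I|}n\Delta_IA.$$
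We claim that
$$|\ell(A)|+\|DA\|_p\asymp\|A\|_*,\qquad\|TA-\ell(A)\,\delta f\|=o(1)\|A\|_*.\tag{3}$$

A long interval of length $2^{-t}n$ has $\omega_I=2^{-t\kappa}$, and there are at most $2^t$ of them. By Hölder's inequality,
$$\sum_{I\in\mathcal L\text{ long}}\frac{|I|}n|\Delta_IA|\le\sum_t2^{-t(1/p-\kappa)}\|DA\|_p\le C\|DA\|_p.$$
This proves the first part of (3).

If $b_M$ is placed on any axis of $\mathbb Z^N$, then $\Gamma_0*b_M=\Gamma_0-\Gamma_0*\phi_M=\delta+o(1)$ in $\ell^p$. So $T$ maps the indicator of each round to $S^{-1}(\delta f+o(1))$. Hence the constant term and the long intervals in (2) contribute $\ell(A)\delta f+o(1)\|A\|_*$ to $TA$.

Now fix a short length $2^t$, and let $B$ be the sum of the terms of (2) with $|I|=2^t$. Let $l\ge0$ be least with $(2M)^{d-l}\le2^t$. Each such $I$ is a union of at most $2M$ blocks with fixed $(j,\sigma,k_1,\dots,k_l)$; if $l=0$, we use $s\le2M$. On each cell,
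$$B_iw_i=u(k_1,\dots,k_l)\,b_M(k_{l+1})\cdots b_M(k_d)$$
for some function $u$. Since $\max|b_M|=1$, the value of $|u|$ on a block inside $I$ is at most $|\Delta_IA|w_I$. The contribution of the cell to $TB$ has norm at most
$$\|\gamma_M\|_1^l\,\|u\|_p\,\|\gamma_M*b_M\|_p^{d-l}\,\|\gamma_M\|_p^{d(N-1)}\,\|g\|\le C\|u\|_p.$$
Apply Hölder's inequality over the $sS$ cells, and use $w_I\le Mw_{\mathcal I}\omega_I$. This gives
$$\|TB\|\le C(sS)^{1/q}(2M)^{1/p}Mw_{\mathcal I}\|DA\|_p=O(M^2S^{-1/p})\|A\|_*.$$
There are $O(\log M)$ lengths and $S\ge M^{20}$, so (3) follows.

**Step 2: replacing each point by a progression.** Let $L_i$ be the power of two with $L_i\le\beta_i^p<2L_i$. By Lemma 4, $L_i\ge M^{8q}$ for large $M$, and $L_i$ takes $O(\log M)$ values. From now on $b_i,\phi_i,\gamma_i,h_i,J_i$ denote the objects of §3.1 with $L=L_i$.

Let $K=\{(i,m):i\in\mathcal I,\ m\in J_i\}$, ordered lexicographically. Each $c=(c_i)\in\mathbb R^K$ decomposes uniquely as
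$$c_i=A_iw_ib_i+c_i',\qquad\sum_mc_i'(m)=0.$$
Here $A_iw_i=\sum c_i/\sum b_i$. By Hölder's inequality,
$$\beta_i|A_iw_i|+\|c_i'\|_p\asymp\|c_i\|_p.\tag{4}$$
Define the norm
$$\|c\|_\diamond=\|A\|_*+\|c'\|_p.$$

*Truncations are bounded by $C$ in this norm.* For a cut between two values of $i$, this is Lemma 4. A cut inside $J_i$ adds a vector supported on $\{i\}\times J_i$, of $\ell^p$ norm at most $\|c_i\|_p$. By (4) its $\diamond$-norm is at most $C\|c_i\|_p$. By (4) and Lemma 4, this is at most $C\|c\|_\diamond$.

Label the points $ke_j\in\mathbb Z^N$, $k\in J_M$, by distinct residues modulo $2NM$. The *colour* $r(i)$ is the triple consisting of $\sigma(i)$, $L_i$, and the sum modulo $2NM$ of the labels of the $d$ components of $x_i$. If $i\ne i'$ have the same colour, then $x_i$ and $x_{i'}$ differ in at least two components.

For large $M$ there are $R\le M^2$ colours. Give each colour its own axis in $\mathbb Z^R$, and let $\Gamma'$ be the tensor product of the corresponding kernels $\gamma_L$. Lemma 3 applies to $\Gamma'$ with $\zeta=O(M^{-2})$.

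In $G=\mathbb Z^R\times(\mathbb Z^N)^d$, the points $y_{i,m}=(me_{r(i)},x_i)$, $m\ne0$, are distinct and nonzero. Put
$$F_c=\sum_{(i,m)\in K}c_i(m)\,\delta_{y_{i,m}}\,g_{\sigma(i)}.$$
We claim that in $\ell^p(G;E)$
$$(\Gamma'\otimes\Gamma)*F_c=\ell(A)\,\delta f+\sum_i\sum_{m\ne0}(\gamma_i*c_i')(m)\,\delta_{y_{i,m}}\,g_{\sigma(i)}+o(1)\|c\|_\diamond.\tag{5}$$

First suppose $c'=0$. With $b_i$ on the axis $r(i)$, (1) gives $\|\Gamma'*b_i-\Gamma'\|_p\le CL_i^{-d}$. Also $|A_iw_i|\le C\|A\|_*$ and $\sum_iL_i^{-d}=o(1)$. So the left side of (5) is $\Gamma'\otimes TA+o(1)\|A\|_*$. Now (3) and $\|\Gamma'-\delta\|_p=o(1)$ give (5).

Next suppose $A=0$. Write
$$\Gamma-\delta=\sum_{l=1}^d\Gamma_0^{\otimes(l-1)}\otimes(\Gamma_0-\delta)\otimes\delta^{\otimes(d-l)}.$$
Fix the $\mathbb Z^R$ variable and all the $\mathbb Z^N$ variables except the $l$-th. By the colouring, this slice contains at most one point of the support of $F_c$. So convolution with $\Gamma_0-\delta$ in the $l$-th variable multiplies $\|F_c\|$ by exactly $\|\Gamma_0-\delta\|_p=o(1)$.

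In each of the other variables the result is still supported on the star. By Lemma 3, the remaining convolutions with $\Gamma_0$ and $\Gamma'$ increase its norm by at most a factor $C$. Thus we may replace $\Gamma$ by $\delta$ in (5), and Lemma 3 for $\Gamma'$ gives the claim. The general case follows by linearity.

**Step 3: passing to the line.** Take a finite subset of $G$ containing $0$ and all the supports above. Choose a homomorphism $\pi:G\to\mathbb R$ under which its points have images more than $2\rho$ apart. The map $\mathcal JF=\sum_y\tau_{\pi(y)}F(y)$ is an isometry on $E$-valued functions supported in this set. Put
$$\tilde g=\mathcal J\big((\Gamma'\otimes\Gamma)g\big),\qquad\lambda_{i,m}=t_{\sigma(i)}+\pi(y_{i,m}),\qquad g_{i,m}=\tau_{\lambda_{i,m}}g.$$
Then $\tilde g$ has compact support, $\|\tilde g-g\|=o(1)$, and (5) becomes
$$\sum_Kc_i(m)\tau_{\lambda_{i,m}}\tilde g=\ell(A)f+\sum_i\sum_{m\ne0}(\gamma_i*c_i')(m)g_{i,m}+o(1)\|c\|_\diamond.\tag{6}$$
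The finitely many $g_{i,m}$ that occur have disjoint supports outside $[-\rho,\rho]$. Keep them and $\tilde g$ fixed. Move the $\lambda_{i,m}$ on the left of (6) slightly, so that they become linearly independent over $\mathbb Q$ and (6) remains true.

**Step 4: the second perturbation.** Give $K$ the involution $(i,m)\mapsto(i,-m)$. Since $b_i$ is even, $(c')^\pm=(c^\pm)'$ and $(c')^-=c^-$. We apply Lemma 5 to two families of functionals of $c$.

* *The functionals $\omega_I\Delta_IA$, $I\in\mathcal L$.* They are even. If one of them involves $A_i$, then $\omega_I\le\|\mathbf 1_{\{i\}}\|_*=\beta_i|w_i|$. So its entries at $(i,m)$ are at most $\beta_i/L_i\le2L_i^{-1/q}\le2M^{-8}$ in modulus. Intervals of equal length form one layer, giving $O(\log M)$ layers.
* *The functionals $(h_i*(c_i')^\pm)(m)$, $(i,m)\in K$.* They are even or odd. Since $b_i$ has constant sign, their entries are at most $2\|h_i\|_\infty\le CL_i^{-\theta}$ in modulus. Fixing $L_i=L$, the number $m$ and the sign gives one layer. There are $4L$ layers for each $L$.

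Since $\theta p>1$, and $L$ runs over powers of two exceeding $M$,
$$\alpha^p\le O(M^{-8p}\log M)+C\sum_LL^{1-\theta p}=o(1).$$
Lemma 5 gives $\eta$ and unit vectors $u_I,u_{i,m}^\pm$. We place the latter to the right of $[-\rho,\rho]$ and of the supports of all $g_{i,m}$. Put $g'=\tilde g+\eta$ and
$$Wc=\sum_i\sum_{m\ne0}(\gamma_i*c_i')(m)g_{i,m}+\sum_{I\in\mathcal L}\omega_I\Delta_IA\,u_I+\sum_{K,\pm}(h_i*(c_i')^\pm)(m)u_{i,m}^\pm.$$
Then $\|g'-g\|=o(1)$. Taking $\varepsilon'$ small and using $\|c^-\|_p\le\|c\|_\diamond$, we get
$$\sum_Kc_i(m)\tau_{\lambda_{i,m}}g'=\ell(A)f+Wc+o(1)\|c\|_\diamond.\tag{7}$$

**Step 5: conclusion.** The functions $f,g_{i,m},u_I,u_{i,m}^\pm$ have disjoint supports and norms in $[\frac12,2]$. Since $\gamma_i+h_i=\delta$,
$$c_i'=\gamma_i*c_i'+h_i*(c_i')^++h_i*(c_i')^-.\tag{8}$$
Together with (1), this gives $\|Wc\|\asymp\|c'\|_p+\|DA\|_p$. By (3),
$$\|\ell(A)f+Wc\|\asymp\|c\|_\diamond.$$
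Define $v_{i,m}$ by $\sum c_i(m)v_{i,m}=\ell(A)f+Wc$. By Step 2 these vectors have basis constant at most $C$. By (7), property 2 holds for large $M$.

The quantities $\ell(A)$, $DA$ and $c'$ can be prescribed independently, and $Wc$ depends only on the last two. So the $v_{i,m}$ span $\mathbb Rf\oplus Z$, where $Z$ is the range of $W$.

It remains to project onto $Z$. The span of the disjointly supported functions $g_{i,m},u_I,u_{i,m}^\pm$ is the range of a contractive projection. Take an element of this span with coefficients $\xi_{i,m},\xi_I,\xi_{i,m}^\pm$. Set $DA=(\xi_I)$, and let $c_i'$ be the primed part of $(\xi_{i,m}+\xi_{i,m}^++\xi_{i,m}^-)_{m\in J_i}$. Map the element to the corresponding $Wc$. This map has norm at most $C$ by (4), and it is the identity on $Z$ by (8).

Proposition 2, and with it Theorem A, is proved. ∎

## 5. The sets in Theorem B

Scalars are now complex. Write $e(x)=e^{2\pi ix}$ and $\hat h(t)=\int h(x)e(xt)\,dx$.

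Given positive integers $M_k$, let $T_k$ be the tree of words of length at most $k$ in the letters $\pm1,\dots,\pm M_k$. The words of length $k$ are its *leaves*. Number the inner vertices of $T_1,T_2,\dots$ as $v=1,2,\dots$, tree by tree, and by increasing length within each tree. The children of $v$ are written $vj$.

Put $\theta_k=1/(k+2)$ and $B_k=(10M_k)^{2M_k+k}$. Choose integers $R_0,R_1,\dots$ such that
$$R_{v-1},\,R_v\ge2^{k+12}kM_kB_k\qquad\text{for inner }v\in T_k,\tag{9}$$
and put $\nu_0=1$, $\nu_{v+1}=R_v\nu_v$. Define integers $n(w)$ by $n(\text{root})=0$ and $n(vj)=n(v)+j\nu_v$.

A finite sum $\sum j_v\nu_v$ with $|j_v|<R_v/2$ determines its digits $j_v$. So different leaves give different integers. Let $\Lambda$ be obtained from $\mathbb Z$ by moving $n(w)$ to $\lambda(w)=n(w)+\theta_k$, for every leaf $w$ of every $T_k$.

**Proposition 6.** *(a) If $1<p\le2$ and $\log M_k\ge k^3q^k$ for all large $k$, then $\Lambda$ is $p$-generating.*

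*(b) If $1<p<2$ and $\log M_k=O(q^k)$, then $\Lambda$ is not $p$-generating.*

Theorem B follows from this and monotonicity in $p$. With $q_0=p_0/(p_0-1)$, take $M_k=\lceil\exp(k^3q_0^k)\rceil$ for $[p_0,\infty)$, and $M_k=\lceil\exp(q_0^k)\rceil$ for $(p_0,\infty)$.

## 6. Proof of Proposition 6(a)

For a $1$-periodic function, $\|\cdot\|_{A^p}$ denotes the $\ell^p$ norm of its Fourier coefficients. For integers $a,L\ge2$ put
$$F(t)=\Big(\frac{\sin\pi Lt}{L\sin\pi t}\Big)^2,\qquad\gamma=(1-F/2)^a,\qquad D=F^a\Big/\int_0^1F^a.$$
Both $\gamma$ and $D$ have degree less than $aL$. Also $\gamma>0$, $\hat D(0)=1$ and $|\hat D|\le1$. We have $0\le1-\gamma\le aF/2$, $\int F=1/L$, $\int F^a\ge1/(2aL)$ and $F(1-F/2)\le\frac12$. Therefore
$$0\le1-\hat\gamma(0)\le a^3L^{1-p},\quad\|1-\gamma\|_{A^p}^p\le a^3L^{1-p},\quad\|\gamma D\|_{A^1}\le8(aL)^22^{-a}.\tag{10}$$

For large $k$ put $a=\lceil k^4q^k\rceil$ and $L_i=\lceil\exp(k^3q^i)\rceil$, $0\le i<k$. Then $aL_i\le M_k$. Consider the subtree of $T_k$ in which each vertex $v$ of length $i$ keeps the children $vj$ with $|j|\le aL_i$. Give such a vertex the polynomials $\gamma_v,D_v$ with parameters $a,L_i$, and put $\epsilon_v=a^3L_i^{1-p}$. Let $U$ be the set of inner vertices of all these subtrees.

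Since $1/(q-1)=p-1$, the $k$-th subtree has
$$n_i\le(4a)^k\exp\big((p-1)k^3(q^i-1)\big)$$
vertices of length $i$. Its inner vertices therefore satisfy, for large $k$,
$$\sum\epsilon_v\le ka^3(4a)^ke^{-(p-1)k^3}\le e^{-k},\qquad\sum\|\gamma_vD_v\|_{A^1}\le e^{O(k^3q^k)}2^{-a}\le e^{-k}.\tag{11}$$

For finite $S\subset U$ put $\Gamma_S(t)=\prod_{v\in S}\gamma_v(\nu_vt)$. By uniqueness of digits, its coefficient sequence is the tensor product of those of the factors. So (10) gives
$$\|\Gamma_S-1\|_{A^p}^p\le\Big(\sum_S\epsilon_v\Big)^p+\prod_S(1+\epsilon_v)-1.$$
Also $\|\Gamma_{S\cup S'}-\Gamma_S\|_{A^p}=\|\Gamma_S\|_{A^p}\|\Gamma_{S'}-1\|_{A^p}$ for disjoint $S,S'$. Hence the product $\Gamma_S$ converges in $A^p$ for every $S\subset U$, with uniformly bounded norm. Moreover $\Gamma_{U\setminus S}\to1$ as finite sets $S$ exhaust $U$.

Let $\varphi$ be a Gaussian. The map $\mathcal JG=\sum\hat G(n)\tau_n\varphi$ is bounded from $A^p$ to $L^p$. Put $g=\mathcal J\Gamma_U$, and let $X$ be the closed span of its $\Lambda$-translates.

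On the $k$-th subtree define $m_{\rm root}=1$ and $m_{vj}=-m_v\hat D_v(j)$. Then $|m_v|\le1$, and by telescoping
$$1-\sum_{w\text{ leaf}}m_we(n(w)t)=\sum_{v\text{ inner}}m_ve(n(v)t)D_v(\nu_vt).$$
Multiply by $\Gamma_U$, apply $\tau_{\theta_k}\mathcal J$, and use (11). This gives $\operatorname{dist}(\tau_{\theta_k}g,X)=O(e^{-k})$.

Let $f\in L^q$ annihilate $X$. The function $H(\lambda)=\int f\,\tau_\lambda g$ is entire, because $g$ is the convolution of a Gaussian with an $L^p$ function. Since $H(\theta_k)=O(e^{-k})$, all its Taylor coefficients at $0$ vanish. Thus $X$ is the closed span of all translates of $g$.

For finite $S$, Wiener's lemma gives $1/\Gamma_S\in A^1$, so $\mathcal J\Gamma_{U\setminus S}\in X$. In the limit $\varphi\in X$. The translates of $\varphi$ span $L^p$, so $X=L^p$. ∎

## 7. Proof of Proposition 6(b)

Regard $[0,1)$ as a probability space. The digits $y_v=\lfloor R_v\{\nu_vt\}\rfloor/R_v$, $v\ge0$, are independent, and $y_v$ is uniform on $G_v=\{0,1/R_v,\dots,1-1/R_v\}$.

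Call $\mathcal B\subset[0,1)$ *$\varepsilon$-thin* if $\mathbb P(\mathcal B)\le\varepsilon$ and
$$\sum_v\alpha_v^{p-1}\,\mathbb P(\mathcal B\mid y_v\in E_v)\le\varepsilon$$
for every finite family of nonempty sets $E_v\subset G_v$ whose densities $\alpha_v=|E_v|/R_v$ satisfy $\sum\alpha_v^{p-1}\le1$.

A generator would give a polynomial with leaf frequencies that is close to $1$ outside a thin set. We show that the trees are too narrow for this.

### 7.1. A restriction inequality

**Lemma 7.** *If $h\in L^p$ and $\tau>0$, the set $\{t\in[0,1):|\hat h(t)|>\tau\}$ is $C_p\tau^{-p}\|h\|_p^p$-thin.*

*Proof.* We prove a one-digit inequality and tensorize it, in the manner of Bonami and Beckner.

Put $\beta=1-p/2$. Let $P(y)=\sum_{r=0}^{R-1}a_re(ry)$ on $\{0,1/R,\dots,1-1/R\}$, with $\|a\|_p=1$ and $\max|a_r|^p=1-s$. Let $E$ have density $\alpha$. Then
$$\mathbb E|P|^p\le\|a\|_2^p\le(1-s)^\beta\le1-\beta s,\qquad\mathbb E(|P|^p\mid E)\le2(1+\alpha^{1-p}s).$$
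For the second bound, remove the largest term and apply the Hölder and Hausdorff–Young inequalities to the rest. So the weight $W=1+\frac\beta2\alpha^{p-2}\mathbf 1_E$ satisfies, for all $a$,
$$\mathbb E(|P|^pW)\le(1+\beta\alpha^{p-1})\|a\|_p^p.\tag{12}$$
With $W=1$ the same holds with constant $1$.

If $t=y+x/R$ with $Ry\in\mathbb Z$, then
$$\sum_na_ne(nt)=\sum_{r=0}^{R-1}e(ry)\Big(e(rx/R)\sum_la_{r+lR}e(lx)\Big).$$
Apply (12) in $y=y_0$ with $x$ fixed, and repeat for the inner sums with the next digit. After the last weighted digit, use $\|\cdot\|_{L^p(0,1)}\le\|\cdot\|_{A^p}$. If $\sum\alpha_v^{p-1}\le1$, we obtain
$$\mathbb E\Big(\Big|\sum a_ne(nt)\Big|^p\prod_vW_v(y_v)\Big)\le e^\beta\|a\|_p^p.$$

For compactly supported $h$ we have $\hat h(t)=\int_0^1e(xt)\sum_nh(x+n)e(nt)\,dx$. Jensen's inequality and $\prod W_v\ge1+\sum(W_v-1)$ now give
$$\mathbb E|\hat h|^p+\frac\beta2\sum_v\alpha_v^{p-1}\mathbb E(|\hat h|^p\mid y_v\in E_v)\le2\|h\|_p^p.$$
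This extends to all $h$ by density. Chebyshev's inequality finishes the proof. ∎

### 7.2. Rigidity

For the root $\rho$ of $T_k$ put $\chi_\rho=e(\theta_k\lfloor\nu_\rho t\rfloor/\nu_\rho)$, and let $\chi_{vj}=\chi_ve(jy_v)$. For inner $v$, the function $\chi_v$ depends only on the *past* $y_0,\dots,y_{v-1}$. By (9), each leaf $w\in T_k$ satisfies
$$|e(\lambda(w)t)-\chi_w(t)|\le2^{-k}/(300B_k),\qquad0\le t<1.\tag{13}$$

**Lemma 8.** *Assume $\log M_k=O(q^k)$. There is $\varepsilon>0$ with the following property. Let $G=\sum c_w\chi_w$ be a finite sum over leaves, let $z\in\mathbb C$, and suppose $|G-z|\le\frac1{50}$ outside an $\varepsilon$-thin set $\mathcal B$. Then $|z|<1$, and $\sum_{w\in T_k}|c_w|\le B_k$ for every $k$.*

*Proof.* We choose a small $\delta\le\frac1{400}$, and then $\varepsilon$ small in terms of $\delta$ and $p$.

**Centering.** Put $\psi(\zeta)=\zeta/\max(1,|\zeta|)$. Set $m_w=c_w$ at the leaves. Working towards the roots, choose $m_v$ so that
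$$D_v(y)=\sum_jm_{vj}e(jy)-m_v\qquad\text{satisfies}\qquad\mathbb E\,\psi(D_v(y_v))=0.$$
Such an $m_v$ exists by minimization, since $\psi$ is the gradient of a coercive $C^1$ function. Telescoping gives
$$G=\sum_{\rho\text{ root}}m_\rho\chi_\rho+\sum_v\chi_vD_v(y_v).$$
Put $E_v=\{y\in G_v:|D_v(y)|>1\}$, $\alpha_v=|E_v|/R_v$ and $s_v^2=\mathbb E|\psi(D_v)|^2$. We will use the implication
$$\mathbb P(|D_v-\zeta|\le\tfrac15)\ge\tfrac9{10}\ \Longrightarrow\ |\zeta|\le\tfrac12.\tag{14}$$
Indeed, if $|\zeta|>\frac12$, the component of $\psi(D_v)$ in the direction of $\zeta$ is at least $\frac3{10}$ on this event and at least $-1$ elsewhere. Its mean would be positive.

**One tree.** Suppose $\sum_{v\in T_k}\alpha_v^{p-1}\le\delta$, and put $S_k=\sum_{v\in T_k}s_v^2$. We claim that the root $\rho$ of $T_k$ satisfies
$$|m_\rho|\le4\sqrt{\alpha_\rho S_k}.\tag{15}$$

Call every leaf *active*. Call an inner vertex $v$ active if $\alpha_vb_v\ge\frac18$, where $b_v$ is the number of its active children.

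Suppose the root is active. Let $n_i$ count the active vertices of length $i$. For $i<k$, Hölder's inequality over these vertices gives
$$n_i^q\le\Big(\sum\alpha_v^{p-1}\Big)^{q-1}\sum\alpha_v^{-1}\le8\delta^{q-1}\sum b_v.$$
Put $K=\delta^{1-q}/8$ and $x_i=Kn_i^{q-1}$. Since $\sum b_v\le n_{i+1}$ and $\sum b_v\le2M_kn_i$, we get $x_{i+1}\ge x_i^q$ and $x_i\le2M_k$. As $x_0=K$, it follows that
$$2M_k\ge K^{q^{k-1}}.$$
For small $\delta$ this is false for every $k$, by the hypothesis on $M_k$. So the root is inactive.

For inactive $v$, write $D_v=P+Q$, where $Q$ collects the terms of the inactive children. The polynomial $P$ has at most $b_v+1$ terms, and $\alpha_v(b_v+1)\le\frac14$. So in $L^2(G_v)$ with normalized measure, $\|P\mathbf 1_{E_v}\|_2\le\frac12\|P\|_2\le\frac12\|D_v\|_2$. Hence $\|D_v\|_2\le2(s_v+\|Q\|_2)$. Also
$$|m_v|=|\mathbb E(D_v-\psi(D_v))|\le\sqrt{\alpha_v}\,\|D_v\|_2.$$
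Therefore
$$|m_v|^2\le8\alpha_v\Big(s_v^2+\sum_{vj\text{ inactive}}|m_{vj}|^2\Big).$$
Sum over inactive $v$ and use $8\alpha_v\le\frac12$. This gives $\sum_{\rm inactive}|m_v|^2\le S_k$. The last display at the root then gives (15).

**Downward induction.** We prove the following statement $H(v)$ for all $v\ge0$:
$$\sum_{u>v}s_u^2\le\tfrac1{400},\qquad\sum_{u>v}\alpha_u^{p-1}\le\delta,\qquad\mathbb P(\mathcal B\mid y_u\in E_u)\ge\tfrac14\ \text{ if }u>v,\ E_u\ne\emptyset.$$
It holds for large $v$, where all later $D_u$ vanish. Assume $H(v)$, and put
$$U_v=\sum_{\rho>v}m_\rho\chi_\rho+\sum_{u>v}\chi_uD_u(y_u).$$
By (15) and Cauchy–Schwarz,
$$\sum_{\rho>v}|m_\rho|\le4\sqrt{\delta/400}\le\tfrac1{100}.\tag{16}$$
The variables $\chi_u\psi(D_u)$ are martingale differences bounded by $1$, with conditional variances $s_u^2$. With probability at least $1-\delta$, no $y_u$ with $u>v$ lies in $E_u$. Chebyshev's inequality thus gives
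$$\mathbb P(|U_v|\le0.11\mid y_0,\dots,y_v)\ge\tfrac12.\tag{17}$$

Let $v\ge1$. Write $G-z=W+\chi_vD_v+U_v$, where $W$ depends only on the past. By (17),
$$\mathbb P(|W+\chi_vD_v|>\tfrac15)\le2\mathbb P(\mathcal B)\le2\varepsilon.$$
So for at least half of the pasts, the conditional probability of this event is at most $4\varepsilon$. For these pasts $|W|\le\frac12$ by (14), and it follows that $\alpha_v\le4\varepsilon$.

For the same pasts, $y_v\in E_v$ implies $|W+\chi_vD_v|>\frac12$. By (17), $\mathbb P(\mathcal B\mid y_v\in E_v)\ge\frac14$ if $E_v\ne\emptyset$. Now $\sum_{u\ge v}\alpha_u^{p-1}\le\delta+(4\varepsilon)^{p-1}\le1$. Thinness improves this to
$$\sum_{u\ge v}\alpha_u^{p-1}\le4\varepsilon\le\delta.$$

Suppose that $S=\sum_{u\ge v}s_u^2>\frac1{400}$; in any case $S\le2$. Put $Y=\sum_{u\ge v}\chi_u\psi(D_u)$ and condition on the past. Then $Y$ has mean $0$ and variance $S$. Expanding the fourth power one increment at a time gives
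$$\mathbb E|Y|^4\le S(6S+4\sqrt S+1)\le38.$$
Hence $\mathbb E|W+Y|^4\le C(\mathbb E|W+Y|^2)^2$ with an absolute $C$. By the Paley–Zygmund inequality, $|W+Y|\ge800^{-1/2}>0.035$ with probability at least an absolute $c_0>0$. With (16), this gives $\mathbb P(\mathcal B)\ge c_0-\delta$. That is impossible if $\delta+\varepsilon<c_0$. So $H(v-1)$ holds.

**Conclusion.** We have $G=U_0$, so (17) gives $|z|\le0.13$.

Let $v\in T_k$ be inner, and put $M=M_k$. Since $\alpha_v\le\frac12$, we have $|D_v|\le1$ on at least half of $G_v$. Choose greedily $2M+1$ of these points at mutual distance at least $1/(20M)$ modulo $1$. This is possible because each choice excludes at most $R_v/(5M)$ points. The corresponding points of the unit circle are at least $1/(5M)$ apart, so Lagrange interpolation gives
$$\sum_j|m_{vj}|\le(2M+1)(10M)^{2M}.$$
Summing over the $(2M)^{k-1}$ vertices of length $k-1$ gives $\sum_{w\in T_k}|c_w|\le B_k$. ∎

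### 7.3. End of the proof

Suppose the $\Lambda$-translates of $g$ span $L^p$. A nonzero finite linear combination of translation operators commutes with translations, and it has dense range by Lemma 1. So it maps generators to generators, and generators are dense in $L^p$.

Choose a generator $g$ close to a Schwartz function whose transform equals $1$ on $[0,2]$. Use its $\Lambda$-translates to approximate a Schwartz function whose transform equals $t$ on $[0,2]$. We obtain a trigonometric polynomial $P$ with frequencies in $\Lambda$, and functions $h_1,h_2$ of arbitrarily small $L^p$ norm, such that
$$P(t)\big(1+\hat h_1(t)\big)=t+\hat h_2(t)\qquad\text{a.e. on }[0,2].$$
Where $|\hat h_1|,|\hat h_2|\le\frac1{1200}$, we have $|P(t)-t|\le\frac1{200}$.

The difference $F(t)=P(t+1)-P(t)$ has no integer frequencies, so $F=\sum c_we(\lambda(w)t)$ is a sum over leaves. Apply Lemma 7 to $h_1$, $h_2$ and their products with $e(x)$. It shows that $|F-1|\le\frac1{100}$ on $[0,1)$ outside an $\varepsilon$-thin set, with $\varepsilon$ from Lemma 8.

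Put
$$\mathcal E=\sum_k\frac{2^{-k}}{300B_k}\sum_{w\in T_k}|c_w|,$$
and let $z\in(0,1]$ be the largest number with $z\mathcal E\le\frac1{100}$. By (13), Lemma 8 applies to $G=z\sum c_w\chi_w$. Its first conclusion gives $z<1$, so $z\mathcal E=\frac1{100}$. Its second conclusion gives $z\mathcal E\le\frac1{300}$. This contradiction proves Proposition 6(b) and Theorem B. ∎
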